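\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Rad}{\mathrm{Rad}}

\begin{document}

\title[Equation Problem over abelian extensions]
{Equation Problem over abelian extensions of hyperbolic groups and over 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liang solved the Equation Problem in central extensions of hyperbolic groups. We show that systems of equations and inequations can be decided, in polynomial space, in every finite extension of such a group. Conversely, the Equation Problem is unsolvable in every extension of a hyperbolic group by $\Z^d$ whose action on $\Z^d$ is not virtually cyclic, and in the Baumslag--Solitar groups $BS(1,m)$ with $|m|\ge2$. We also prove that the fundamental group of a closed orientable 3-manifold without Nil or Sol summands has decidable existential theory.
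\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group. An {\em equation} over $G$ is an expression $w=1$, where $w$ is a word in variables, generators of $G$ and their inverses. An {\em inequation} is an expression $w\ne1$. The {\em Equation Problem}, or Diophantine problem, in $G$ is {\em solvable} if an algorithm decides which finite systems of equations have a solution in $G$. If inequations can be allowed as well, then the {\em existential theory} of $G$ is decidable.

Makanin \cite{Mak} solved the Equation Problem in free groups, and Rips and Sela \cite{RS} in torsion-free hyperbolic groups. Dahmani and Guirardel \cite{DG} decided the existential theory of every hyperbolic group, and Ciobanu and Elder \cite{CE} showed that polynomial space suffices. Liang \cite{Liang} solved the Equation Problem in central extensions of hyperbolic groups. His theorem covers neither inequations nor finite extensions, and it gives no complexity bound. Ciobanu, Holt and Rees \cite{CHR} handled inequations and finite extensions for direct products of hyperbolic groups. Gray and Levine \cite{GL} pointed out that Liang's theorem misses some Seifert manifolds with hyperbolic base, and conjectured that the Equation Problem is solvable for all of them.

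In this paper we ask how far centrality can be relaxed. Consider an extension
\begin{equation}\label{ext}
1\longrightarrow A\longrightarrow E\stackrel{p}{\longrightarrow}\Gamma\longrightarrow1,\qquad A\cong\Z^d,\quad \Gamma\text{ hyperbolic}.
\end{equation}
Finitely generated abelian kernels with torsion give no further groups $E$, since we may replace $A$ by a torsion-free multiple $nA$. Let $\rho:E\to\GL(A)$ be the conjugation action and put $H=\rho(E)$. An {\em inequality} is a condition ``$x\in A$ and $f(x)\ge0$'', where $f:A\to\Z$ is a homomorphism.

\begin{theorem}\label{Main}
Let $E$ be an extension as in \eqref{ext}.
\begin{enumerate}
\item If $H$ is finite, then one can decide in polynomial space whether a system of equations, inequations and inequalities has a solution in $E$.
\item If $H$ is not virtually cyclic, then the Equation Problem in $E$ is unsolvable.
\item If $H$ is infinite, then it is undecidable whether a system of equations and inequalities has a solution in $E$.
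\end{enumerate}
\end{theorem}

Like Liang's algorithm, ours is uniform in the group.

\begin{corollary}\label{uniform}
There is an algorithm which, given a finite presentation of a group $E$ that is virtually a central extension of a hyperbolic group, and a system of equations and inequations over $E$, decides whether the system has a solution. For fixed $E$ the problem is in {\rm PSPACE}. In particular, the conjecture of Gray and Levine holds.
\end{corollary}

With inequalities, Theorem \ref{Main} is a complete dichotomy. For equations alone it does not settle the case where $H$ is virtually $\Z$. We cannot decide that case in general; it includes the Sol lattices $\Z^2\rtimes\Z$. We do settle its analogue with kernel $\Z[1/m]$.

\begin{theorem}\label{BS}
For $|m|\ge2$, the Equation Problem in $BS(1,m)=\Z[1/m]\rtimes\Z$ is unsolvable.
\end{theorem}

A positive solution for $BS(1,m)$ was announced in \cite{KLM}, but the claim was later restricted to quadratic equations (see \cite{KM1}). The general case is left unsettled in \cite[Section 8]{KM2}.

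Liang's motivating examples were 3-manifold groups. Aschenbrenner, Friedl and Wilton \cite[Question 5.2]{AFW} asked whether the Equation Problem is solvable in all of them. Gray and Levine \cite{GL} showed that it is unsolvable for Nil manifolds, and proposed classifying the solvable cases. For closed orientable manifolds we do this up to the Sol case.

\begin{theorem}\label{manifolds}
Let $M$ be a closed orientable 3-manifold with no prime summand modelled on Sol. The following are equivalent.
\begin{enumerate}
\item The existential theory of $\pi_1(M)$ is decidable.
\item The Equation Problem in $\pi_1(M)$ is solvable.
\item No prime summand of $M$ is modelled on Nil.
\end{enumerate}
\end{theorem}

The main new case is that of graph manifolds. The passage from these to general manifolds uses theorems of Dahmani \cite{Dah} and of Diekert and Lohrey \cite{DL}.

Section \ref{P} collects the results we quote, explains the idea behind Theorem \ref{Main}, and proves two lemmas on extensions. Theorem \ref{Main} and Corollary \ref{uniform} are proved in Section \ref{S3}, Theorem \ref{BS} in Section \ref{S4}, and Theorem \ref{manifolds} in Section \ref{S5}.

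\section{Preliminaries}\label{P}

\subsection{Equation Problem in hyperbolic groups}

A system is {\em triangular} if it has the form $x_{i,1}x_{i,2}x_{i,3}=1$, $1\le i\le n$, where the $x_{i,j}$ are variables, not necessarily distinct. The index $j$ is read modulo $3$.

\begin{proposition}[Rips--Sela, Dahmani--Guirardel]\label{lift}
From a presentation of a hyperbolic group $\Gamma$ one can compute a presentation of a virtually free group $V$, an epimorphism $\pi:V\to\Gamma$, a constant $\kappa$, and a regular language $\cL$ over the generators of $V$, with the following properties.
\begin{enumerate}[\rm(a)]
\item For $g\in\Gamma$, the set $\cL_g$ of words in $\cL$ that project to $g$ is finite and computable.
\item Let $(g_x)$ be a solution in $\Gamma$ of a triangular system of $n$ equations. Then there are $v_x\in\pi^{-1}(g_x)$, represented by words in $\cL$, and $l_{i,j},c_{i,j}\in V$, such that
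\[
v_{x_{i,j}}=l_{i,j}\,c_{i,j}\,l_{i,j+1}^{-1},\qquad |c_{i,j}|\le\kappa n,\qquad \pi(c_{i,1}c_{i,2}c_{i,3})=1 .
\]
\end{enumerate}
\end{proposition}

This is \cite[Proposition 9.10]{DG}, which rests on \cite{RS}; see \cite{CE} for the linear dependence on $n$. In \cite{DG} the $v_x$ are uniform quasi-geodesics in a graph quasi-isometric to $\Gamma$. They are therefore represented by words that project to uniform quasi-geodesics in $\Gamma$ (compare \cite[Lemma 3.1]{Liang}). Following \cite{Dah}, we take for $\cL$ the words that project to local quasi-geodesics with these constants, at a large enough scale. This language is regular, and (a) follows from the local-to-global principle \cite[Chapter 3, Theorem 1.4]{CDP}.

A {\em rational constraint} requires a variable to lie in the image of a given regular language.

\begin{theorem}[\cite{DG}, \cite{DE}]\label{vf}
Solvability of systems of equations with rational constraints is decidable uniformly in virtually free groups. For a fixed group, and constraints from a fixed finite list, the problem is in {\rm PSPACE}.
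\end{theorem}

An involution $a\mapsto\bar a$ of an alphabet $\Sigma$, possibly with fixed points, extends to $\Sigma^*$ by reversing the order of letters. Our {\em word equations} are equations in $\Sigma^*$ that may use this involution.

\begin{theorem}[\cite{DGH}]\label{we}
Solvability of systems of word equations with regular constraints over a finite alphabet is decidable.
\end{theorem}

A relation on a group is {\em definable} if it is a finite union of projections of solution sets of systems of equations. Definable relations are closed under conjunction, disjunction and existential quantification. By Matiyasevich's theorem \cite{Mat}, the Equation Problem is unsolvable once a copy of $(\Z,+,\times)$ is given by definable relations. We also need the following extension of his theorem.

\begin{theorem}[\cite{KP}, \cite{ABHS}]\label{H10}
Let $\cO_K$ be the ring of integers of a number field $K$. No algorithm decides whether a polynomial over $\cO_K$ has a zero with coordinates in $\cO_K$.
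\end{theorem}

\subsection{Idea of the proof of Theorem \ref{Main}}

Liang lifts solutions from $\Gamma$ to $E$ by a set-theoretic section, and controls its cocycle by automata built from the work of Neumann and Reeves \cite{NR}. We lift from $V$ instead. Since $V$ is virtually free, $\pi$ lifts to a {\em homomorphism} $s$ once $A$ has been enlarged by a finite index. The error in the $i$-th equation is then a conjugate of $s(c_{i,1}c_{i,2}c_{i,3})$. If $H$ is finite, this error has finitely many possible values, so the system separates into one over $V$ and a linear one.

If $H$ is infinite, then $A$ is definable, and variables act on it as integer matrices. When $H$ contains a free group, these matrices are so numerous that a counting argument recovers a ring of algebraic integers from them.

\subsection{Abelian extensions of hyperbolic groups}

We write abelian kernels additively when convenient.

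\begin{lemma}\label{split}
Suppose that $H$ is finite. Let $\pi:V\to\Gamma$ be a homomorphism from a finitely generated virtually free group. One can compute
\begin{enumerate}[\rm(a)]
\item an extension $1\to A'\to E'\stackrel{p}{\to}\Gamma\to1$ containing \eqref{ext}, with $A'=\frac1mA$ for some $m\ge1$;
\item a homomorphism $s:V\to E'$ with $ps=\pi$;
\item a finite quotient $\theta:V\to Q$ such that $\theta(v)$ determines both the action of $v$ on $A'$ and the coset $A(v)=\{a\in A' : a\,s(v)\in E\}$ of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be the index of a free subgroup of finite index in $V$. By restriction and transfer, $m$ annihilates $H^2(V;A)$. Put $E'=(A'\rtimes E)/\{(a,a^{-1}):a\in A\}$; it contains $E$ with index $m^d$. Under the isomorphism $A'\cong A$, the map $H^2(V;A)\to H^2(V;A')$ is multiplication by $m$, so it vanishes. Hence the pull-back of $E'$ to $V$ splits, which gives $s$. Let $Q$ be the image of $V$ in $\GL(A')\times\mathrm{Sym}(E'/E)$. It is finite, and $s(\ker\theta)\subset E$, which gives (c). Since $V$ is finitely presented, $m$ and $s$ can be found by search, and $\theta$ by coset enumeration.
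\end{proof}

\begin{lemma}\label{defA}
Suppose that $H$ is infinite. Then $A$ is definable in $E$, and so is $\langle g\rangle A$ whenever $p(g)$ has infinite order.
\end{lemma}

\begin{proof}
The group $C=\ker\rho$ is the centralizer of a basis of $A$, so it is definable. If $p(C)$ is finite, put $D=C$. Otherwise $p(C)$ is an infinite normal subgroup of infinite index, and $\Gamma$ is non-elementary. Then $p(C)$ contains an element of infinite order, and a conjugate of it, whose centralizers have finite intersection. Lift both to $C$, and let $D$ be the centralizer in $C$ of the two lifts.

In both cases $D$ is definable and contains $A$ with some finite index $m$. The set $\{x^m:x\in D\}$ lies between $mA$ and $A$, so $A$ is a finite union of its translates.

It follows that equations in $\Gamma$ are definable conditions in $E$. The centralizer of $p(g)$ in $\Gamma$ contains $\langle p(g)\rangle$ as a central subgroup of finite index. The same argument with powers therefore defines $\langle p(g)\rangle$.
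\end{proof}

Thus, when $H$ is infinite, we may quantify over the {\em exponents} $n\in\Z$ of $g$, represented by the cosets $g^nA$. Addition of exponents is definable, and so is the relation $b=\rho(g)^na$ for $a,b\in A$.

\section{Proof of Theorem \ref{Main}}\label{S3}

\subsection{Finite actions}

We prove (1). Fix the data given by Proposition \ref{lift} and Lemma \ref{split}. By adding variables we make the system triangular, with $n$ equations, where $n$ is linear in the input size. The variables then carry side conditions of three kinds: $x=e$, with $e$ a generator or $1$; $x\ne1$; and inequalities.

Let $\Theta$ be the finite set of all ways to make the following choices.
\begin{enumerate}[(i)]
\item Choose $c_{i,j}\in V$ with $|c_{i,j}|\le\kappa n$ and $\pi(c_{i,1}c_{i,2}c_{i,3})=1$.
\item For each condition $x\ne1$, choose one of the alternatives $p(x)=1$ and $p(x)\ne1$. Call $x$ {\em pinned} if the value of $p(x)$ is now prescribed, by this choice or by a side condition. Discard contradictory choices.
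\item For each pinned $x$, choose $\hat v_x\in\cL_{p(x)}$.
\item Choose values in $Q$ for all $\theta(v_x)$ and $\theta(l_{i,j})$.
\end{enumerate}

For $t\in\Theta$, let $\mathcal V_t$ be the following system over $V$, with unknowns $v_x$ and $l_{i,j}$. Its equations are $v_{x_{i,j}}=l_{i,j}c_{i,j}l_{i,j+1}^{-1}$, and $v_x=\hat v_x$ for pinned $x$. Its rational constraints are the chosen values of $\theta$, and the condition that $v_x$ is represented in $\cL\setminus\cL_1$ whenever $p(x)\ne1$ was chosen.

Let $\mathcal W_t$ be the following system with unknowns $a_x\in A'$. It requires $a_x\in A(v_x)$ for all $x$. If the $i$-th equation is $xyz=1$, it requires
\begin{equation}\label{linear}
a_x+v_x\cdot a_y+v_xv_y\cdot a_z+l_{i,1}\cdot s(c_{i,1}c_{i,2}c_{i,3})=0 .
\end{equation}
Here $s(c_{i,1}c_{i,2}c_{i,3})\in A'$ by (i). Finally, for pinned $x$ it requires $a_xs(\hat v_x)$ to satisfy the side conditions on $x$. By Lemma \ref{split}(c), $\mathcal W_t$ depends only on $t$. It consists of linear equations, inequations, inequalities and congruences over $\Z$.

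\begin{Claim}
The given system has a solution if and only if both $\mathcal V_t$ and $\mathcal W_t$ have solutions for some $t\in\Theta$.
\end{Claim}

\begin{proof}
Take a solution of $\mathcal V_t$ and any $a_x\in A'$, and put $e_x=a_xs(v_x)$. If the $i$-th equation is $xyz=1$, then $v_xv_yv_z=l_{i,1}c_{i,1}c_{i,2}c_{i,3}l_{i,1}^{-1}$. Since $s$ is a homomorphism, $e_xe_ye_z$ equals the left side of \eqref{linear}.

If $(a_x)$ solves $\mathcal W_t$, then the $e_x$ lie in $E$ and satisfy the equations and the side conditions on pinned variables. Every other side condition is an inequation $x\ne1$ with $v_x$ represented in $\cL\setminus\cL_1$. It holds because $p(e_x)=\pi(v_x)\ne1$.

Conversely, let $(e_x)$ be a solution in $E$, and apply Proposition \ref{lift} to $(p(e_x))$. The resulting elements determine some $t\in\Theta$ and solve $\mathcal V_t$. By the computation above, the elements $a_x=e_xs(v_x)^{-1}$ solve $\mathcal W_t$.
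\end{proof}

Theorem \ref{vf} now gives decidability. For the space bound, guess $t$, which has polynomial size. The constraints of $\mathcal V_t$ come from a fixed finite list, so $\mathcal V_t$ is decided in polynomial space. Dehn's algorithm in $\Gamma$ computes $s(c_{i,1}c_{i,2}c_{i,3})$ in $O(n)$ reductions. Each contributes an element of $A'$ from a fixed finite set, because $H$ is finite. So $\mathcal W_t$ is computed in polynomial time, and its solvability is in NP. Savitch's theorem completes the proof of (1). \qed

\begin{proof}[Proof of Corollary \ref{uniform}]
Enumerate the normal subgroups $E_0$ of finite index in $E$, together with finite sets of provably central elements of $E_0$. Run Papasoglu's test for hyperbolicity \cite{Pap} on all the quotients in parallel. This eventually finds an $E_0$ that is a central extension of a hyperbolic group.

The group $E_0$ is biautomatic \cite{NR}, so its centre $Z$ can be computed, with a presentation \cite[Proposition 1.1]{BR}. The centre of a hyperbolic group is finite or of finite index, so $E_0/Z$ is hyperbolic. Let $A$ be a torsion-free multiple $nZ$, $n\ge1$. Then $A$ is normal in $E$, the group $E/A$ is hyperbolic, and $H$ is finite. All further steps of the proof above are effective in these data.

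A Seifert manifold with hyperbolic base has a fundamental group of the form \eqref{ext} with $d=1$, which gives the last assertion.
\end{proof}

\subsection{Actions that are not virtually cyclic}

We prove (2). By the Tits alternative, $H$ contains a free group of rank two or is virtually solvable. In the second case it is virtually polycyclic, by Mal'cev's theorem on subgroups of $\GL_d(\Z)$. As it is not virtually cyclic, it then contains $\Z^2$.

\medskip\noindent{\bf Case 1: $H$ contains $\Z^2$.}
The argument in this case is that of Ciobanu and Garreta \cite{CG} for abelianisation constraints, which goes back to B\"uchi and Senger. Choose $g,h\in E$ such that $\rho(g),\rho(h)$ form a basis of a copy of $\Z^2$. We claim that $c=ab$ if and only if there is $z\in E$ with
\[
[z,g^ah]\in A\qquad\text{and}\qquad\rho(z)=\rho(g^ch^b).
\]
If $c=ab$, take $z=(g^ah)^b$. Conversely, $p(g^ah)$ has infinite order, so it generates a subgroup of finite index in its centralizer. Hence $p(z)^k=p(g^ah)^l$ for some $k\ge1$ and $l\in\Z$. Applying $\rho$ gives $k(c,b)=l(a,1)$, so $c=ab$.

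This relation is definable by Lemma \ref{defA}. Taking $a=1$ identifies the exponents of $h$ with those of $g$. So multiplication of exponents is definable.

\medskip\noindent{\bf Case 2: $H$ contains a free group of rank two.}
Let $R\subset\mathrm{End}(A)$ be the ring spanned by $H$. In the finite-dimensional algebra $R_\Q=R\otimes\Q$, some product $\mathfrak m_1\cdots\mathfrak m_k$ of maximal two-sided ideals is zero. Put
\[
A_0=0,\qquad A_j=\{a\in A:\mathfrak m_1\cdots\mathfrak m_j\,a=0\}.
\]
These subgroups increase to $A_k=A$ and are $H$-invariant. They are definable, being common kernels of finitely many elements of $R$. Each $A_j/A_{j-1}$ is torsion-free, and $\mathfrak m_j$ annihilates its rationalization.

The subgroup of $H$ acting trivially on all these quotients is nilpotent. So for some $j$ the image of $H$ in $\GL(L)$, where $L=A_j/A_{j-1}$, is not virtually solvable. This image contains a free group $F$ of rank two. The simple algebra $S=R_\Q/\mathfrak m_j$ acts faithfully on $L\otimes\Q$. We denote images in $S$ by bars. Let $K$ be the centre of $S$, a number field, and let $\cO=\{u\in K:uL\subset L\}$, an order in $K$.

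A {\em term} is an expression $r(\mathbf y)$ built by addition and multiplication from elements of $R$ and symbols $\rho(y_i)$, where the $y_i$ are variables over $E$. The relation $b=r(\mathbf y)a$ is definable. Testing on generators of $A_j$, we see that for any terms the condition
\begin{equation}\label{incl}
\bar rL\subset\bar r_1L+\bar r_2L
\end{equation}
is definable. Call $r$ {\em scalar} if $\bar r(\mathbf y)\in K$ for all $\mathbf y$. Its {\em values} $\bar r(\mathbf y)$ then lie in $\cO$.

\begin{Claim}\label{ratios}
There is a scalar term $r$ such that every element of $K$ is a quotient of two values of $r$.
\end{Claim}

\begin{proof}
We use a doubling argument of the kind familiar from the sum-product problem; compare \cite{EM}. Fix a norm on $K\otimes\mathbb R$. For a scalar term $r$ with set of values $X$, put
\[
\delta(r)=\limsup_{T\to\infty}\frac{\log\#\{u\in X:\|u\|\le T\}}{\log T}\ \le\ [K:\Q].
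\]

Let $\varphi_1,\dots,\varphi_e:S\to K$ be $K$-linear coordinates on $S$. As $S$ is central simple over $K$, each has the form $x\mapsto\sum_i a_ixb_i$ with $a_i,b_i\in S$. After multiplying the coordinates by a positive integer, we may take $a_i,b_i\in\bar R$. So each $\varphi_i(\overline{\rho(y)})$ is given by a scalar term. The ball of radius $n$ in $F$ has at least $3^n$ elements, whose coordinates have norm at most $C^n$ for a constant $C>1$. Some coordinate takes at least $3^{n/e}$ values on this ball. Hence $\delta(r)>0$ for some scalar term $r$.

Let $X$ be its set of values. Suppose that some $u\in K$ is not a quotient of two elements of $X-X$. Write $u=\bar\alpha/\beta$, with $\alpha\in R$ and $\beta$ a positive integer. Then $(x,x')\mapsto\beta x+\bar\alpha x'$ is injective on $X\times X$. So the scalar term $\beta r(\mathbf y)+\alpha r(\mathbf y')$ has exponent $\delta$ at least $2\delta(r)$. Since $\delta$ is bounded, this can happen only finitely many times. When the process stops, $r(\mathbf y)-r(\mathbf y')$ is the required term.
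\end{proof}

\begin{Claim}\label{nonzero}
For a scalar term $r$, the condition $\bar r(\mathbf y)\ne0$ is definable.
\end{Claim}

\begin{proof}
Fix a prime $q>2^d+1$. Choose $g\in E$ whose image $U\in\GL(L)$ has infinite order and is congruent to $1$ modulo $q$. We show that $u\in\cO$ is nonzero if and only if
\[
(U-1)L\subset uL+(U^n-1)L\qquad\text{for some }n\equiv2\pmod q .
\]
This condition is definable by \eqref{incl} and Lemma \ref{defA}.

If $u\ne0$, then some $U^k$ with $k\ge1$ acts trivially on the finite group $L/uL$. Choose $n\equiv2\pmod q$ coprime to $k$. Then $U-1$ lies in the ideal of $\Z[U^{\pm1}]$ generated by $U^k-1$ and $U^n-1$, and the inclusion follows.

If $u=0$, the inclusion says that the Laurent polynomial $(U^n-1)/(U-1)$ acts surjectively on $(U-1)L\cong L/\ker(U-1)$. This lattice has some rank $e$ with $1\le e\le d$, and $U$ acts on it trivially modulo $q$. So the determinant of the operator is congruent to $2^e\not\equiv\pm1\pmod q$, a contradiction.
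\end{proof}

Let $r$ be as in Claim \ref{ratios}. The elements of $\cO$ are exactly the quotients $\bar r(\mathbf y)/\bar r(\mathbf y')$ with $\bar r(\mathbf y')\ne0$ and $\bar r(\mathbf y)L\subset\bar r(\mathbf y')L$. These conditions are definable by Claim \ref{nonzero} and \eqref{incl}.

Now take a polynomial equation over $\cO_K$. As $\cO$ has finite index in $\cO_K$, it is equivalent to a finite disjunction of polynomial equations with unknowns in $\cO$. After scaling, their coefficients lie in $\bar R\cap K$. Substitute a quotient as above for each unknown, and clear denominators. Each equation then says that a term vanishes in $S$, which is a case of \eqref{incl}. Theorem \ref{H10} completes the proof of (2). \qed

\subsection{Inequalities}

We prove (3), adapting an argument of Pheidas \cite{Phe}. In this subsection definitions may use inequalities.

Let $e_1,\dots,e_d$ be a basis of $A$. The subgroups $\Z e_i$ and $\Z(e_1+e_i)$ are definable. Hence so are the coordinate maps from $A$ to $\Z e_1$, which we identify with $\Z$, and so is the order on $\Z$. We must define multiplication on this copy of $\Z$.

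An infinite subgroup of $\GL_d(\Z)$ contains an element $U=\rho(g)$ of infinite order. Passing to a power, we may assume that no eigenvalue of $U$ is a root of unity other than $1$. Then $\ker(U^n-1)=\ker(U-1)$ for $n\ne0$, and this is a proper direct summand of $A$. Choose $f:A\to\Z$ vanishing on it, and $v\in A$ with $f(v)=1$.

We claim that $z=xy$ if and only if there are exponents $k,n,N$, an entry $D$ of the matrix $U^k$, and $w,w'\in A$, such that
\begin{gather*}
U^n\ne1,\qquad |D|>\max(1,|x|,|y|,|z|),\\
(U^n-1)w=(U^N-1)v,\qquad (U^n-1)w'=(U^N-1)(yv),\\
f(w)\equiv x,\qquad f(w')\equiv z\pmod{D^3}.
\end{gather*}
These conditions are definable. Indeed, we multiply an integer by $D$ by applying $U^k$ to a multiple of a basis vector and reading off a coordinate.

If the conditions hold, then $w'-yw\in\ker(U-1)$, so $f(w')=yf(w)$. Thus $z\equiv xy\pmod{D^3}$. Since $|z-xy|<|D|^3$, we get $z=xy$.

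Conversely, let $z=xy$. Choose $k$ such that $U^k$ has a large entry $D$, and $n\ge1$ with $U^n\equiv1\pmod{D^3}$. Put $N=nx$. The Laurent polynomial $T=(U^{nx}-1)/(U^n-1)$ in $U^n$ is congruent to $x$ modulo $D^3$. So $w=Tv$ and $w'=yTv$ satisfy the conditions. This completes the proof of Theorem \ref{Main}. \qed

\section{Proof of Theorem \ref{BS}}\label{S4}

Write $BS(1,m)=R\rtimes\langle t\rangle$, where $R=\Z[1/m]$ and $t$ acts by multiplication by $m$. Both factors are centralizers, so both are definable. Put $q=m^2$, and represent $n\in\Z$ by $t^{2n}$. Addition of these exponents is definable, as is the relation $b=q^na$ on $R$. So if $F$ and $F'$ are integer polynomials in powers $q^{n_1},\dots,q^{n_k}$, then divisibility $F\mid F'$ in $R$ is a definable relation on the $n_i$. We will define multiplication of exponents.

\subsection{Divisibility}

Put $D_n=q^n-1$. For $n\ne0$ we have $R/D_nR=\Z/D_{|n|}\Z$, and
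\begin{equation}\label{cong}
[k]_n:=D_{kn}/D_n\equiv k\pmod{D_n}.
\end{equation}
The use of such congruences goes back to Matiyasevich \cite{Mat}, Denef \cite{Den} and Pheidas \cite{Phe}.

The relation $n\mid N$ is equivalent to $D_n\mid D_N$, so it is definable. The condition $n\ne0$ is definable too: it holds if and only if $n\mid j$ and $5k+2\mid j+1$ for some $j,k$. We may therefore use the symbols $[k]_n$ in divisibility conditions, by taking the multiple $kn$ of $n\neq 0$ as the variable and clearing denominators.

Write $x\lhd y$ if $x\ne0$ and $D_x^2\mid D_y$. This relation is definable, and by \eqref{cong},
\begin{equation}\label{lhd}
x\lhd y\iff x\ne0\ \text{ and }\ xD_{|x|}\mid y .
\end{equation}

\subsection{Controlling prime divisors}

Fix a prime $\ell$ dividing $m$, and a power $b$ of $\ell$ that does not divide $q$. Let $\Phi$ be the $b$-th cyclotomic polynomial. For a prime $r\ne\ell$, it has a root modulo $r$ if and only if $r\equiv1\pmod b$. In that case it has a root modulo every power of $r$, by Hensel's lemma.

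Write $\Rad(n,N)$ if $n$ and $N$ are nonzero, $n\mid N$, and $\Phi$ has a root modulo $Q=D_{bN}/D_{bn}$. By \eqref{cong}, the last condition says that $Q\mid\Phi([k]_{bN})$ for some $k$. So $\Rad$ is definable.

The next lemma extends the solution of a well-known olympiad problem: $2^n-1$ divides a number of the form $k^2+9$ exactly when $n$ is a power of two.

\begin{lemma}\label{rad}
If $N/n$ is a power of $\ell$, then $\Rad(n,N)$ holds. If $\Rad(n,N)$ holds, then every prime divisor of $N$ divides $\ell n$.
\end{lemma}

\begin{proof}
Changing the sign of $n$ or $N$ multiplies $Q$ by a unit, so we may assume $n,N>0$. Then $Q$ is a positive integer coprime to $q$, and in particular to $\ell$.

Let $N=\ell^jn$ and $u=q^{bn}$, so that $Q=1+u+\dots+u^{\ell^j-1}$. Let $r$ be a prime divisor of $Q$. Then $u^{\ell^j}\equiv1\pmod r$. Also $u\not\equiv1\pmod r$, since otherwise $Q\equiv\ell^j$. So the order of $u$ modulo $r$ is divisible by $\ell$. As $u$ is a $b$-th power, $b$ divides $r-1$. The Chinese remainder theorem gives a root of $\Phi$ modulo $Q$.

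Now suppose that $\Rad(n,N)$ holds, and that a prime $p$ divides $N$ but not $\ell n$. The $p$-th cyclotomic polynomial divides $(X^{bN}-1)/(X^{bn}-1)$, so $P=1+q+\dots+q^{p-1}$ divides $Q$. Hence every prime divisor of $P$ is congruent to $1$ modulo $b$, and so is $P$. But $P-1=q(1+q+\dots+q^{p-2})$, and the second factor is coprime to $\ell$. So $b\mid q$, a contradiction.
\end{proof}

\subsection{Multiplication}

\begin{Claim}
Let $x,y,z\equiv1\pmod\ell$. Then $z=xy$ if and only if there are integers $d,e,e',n,k_x,k_y,k_z$ such that
\begin{enumerate}[\rm(a)]
\item $\ell\mid d$, $\Rad(1,d)$, $x\lhd d-1$, $y\lhd d-1$ and $z\lhd d-1$;
\item $d\lhd e$ and $\Rad(e',e)$;
\item $n\ne0$ and $d\mid n$, and modulo $e'$ we have $n\equiv1$, $k_xn\equiv x$, $k_yn\equiv y$, $k_zn\equiv z$;
\item $D_d$ divides $[k_z]_n-[k_x]_n[k_y]_n$.
\end{enumerate}
\end{Claim}

\begin{proof}
Suppose that $z=xy$. The numbers $xD_{|x|}$, $yD_{|y|}$ and $zD_{|z|}$ are coprime to $\ell$. Choose a power $d>1$ of $\ell$ that is congruent to $1$ modulo all three. Put $e'=D_d$ and $e=de'$. Then (a) and (b) hold by \eqref{lhd} and Lemma \ref{rad}. As $d$ and $e'$ are coprime, there is a nonzero multiple $n$ of $d$ with $n\equiv1\pmod{e'}$. Take $k_x=x$, $k_y=y$ and $k_z=z$. Then (c) holds, and (d) follows from \eqref{cong} because $D_d\mid D_n$.

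Conversely, assume (a)--(d), and put $B=\max(|x|,|y|,|z|)$. By Lemma \ref{rad}, $|d|$ is a power of $\ell$, and $|d|>1$. Let $r$ be a prime divisor of $D_{|d|}/D_{|d|/\ell}$. Then $r\ne\ell$, so $q$ has order exactly $|d|$ modulo $r$. Using \eqref{lhd} we obtain
\[
r\ \ge\ |d|+1\ \ge\ |d-1|\ \ge\ 4^B-1\ >\ B^2+B\ \ge\ |z-xy| .
\]
By (b) and \eqref{lhd}, $r$ divides $e$. So $r$ divides $e'$, by Lemma \ref{rad}. Now (c) gives $k_x\equiv x$, $k_y\equiv y$ and $k_z\equiv z$ modulo $r$. Finally, (d) and \eqref{cong} give $k_z\equiv k_xk_y\pmod r$. Thus $r$ divides $z-xy$, and so $z=xy$.
\end{proof}

Conditions (a)--(d) are definable, with the products $k_xn$, $k_yn$, $k_zn$ as variables. For arbitrary integers, $z=xy$ is equivalent to
\[
1+\ell(x+y)+\ell^2z=(1+\ell x)(1+\ell y).
\]
So multiplication of exponents is definable, and Theorem \ref{BS} follows. \qed

\section{Proof of Theorem \ref{manifolds}}\label{S5}

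\subsection{Word equations with conditions on exponents}

A {\em Presburger condition} is one expressible in $(\Z,+,<)$. The proof of the next lemma is a variant of the classical argument that bounds the exponent of periodicity in Makanin's algorithm.

\begin{lemma}\label{exponents}
Consider a system of word equations with regular constraints over a finite alphabet. Suppose that the constraints include $x_i\in w_i^*$ for $1\le i\le r$, where the $w_i$ are nonempty words. It is decidable whether there is a solution in which $(|x_1|,\dots,|x_r|)$ satisfies a given Presburger condition.
\end{lemma}

\begin{proof}
We may assume that every equation has the form $xy=z$ or $x=\bar y$, with constants encoded by constraints. Let $\mu$ be a homomorphism to a finite monoid, of order $h$, that recognizes all the constraints. Let $P$ be a common multiple of the $|w_i|$, and put $N=h!\,P$. Then $\mu(v)$ is idempotent for every word $v$ of length $N$ with period $P$.

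A {\em run} in a word is a maximal occurrence of a subword with period $P$, provided its length is at least $3N$. Its {\em core} is obtained by removing its first and last $P$ letters. Distinct runs overlap in fewer than $P$ letters. So a core meets no other run, and each position lies in at most two runs.

Call $f:\mathbb N\to\mathbb N$ {\em admissible} if $f(n)=n$ for $n<3N$, while $f(n)\ge3N$ and $f(n)\equiv n\pmod N$ for $n\ge3N$. Let $\sigma_f(u)$ be obtained from $u$ by inserting or deleting periods in each core, so that a run of length $n$ acquires length $f(n)$. The result does not depend on where in the core this is done, so $\sigma_f$ commutes with the involution. Cores have length at least $N$ before and after the change, so $\mu\sigma_f=\mu$. For $u\in w_i^*$ we have $|\sigma_f(u)|=f(|u|)$.

Suppose that $xy=z$. At most two runs of $z$ cross the junction, and all other runs of $z$ are runs of $x$ or of $y$. The remaining runs of $x$ and $y$ are those parts of crossing runs that have length at least $3N$, and their cores lie in the cores of the crossing runs. Hence $\sigma_f(x)\sigma_f(y)=\sigma_f(z)$, provided that $f(a)+f(b)=f(a+b)$ for every crossing run with $a$ letters in $x$ and $b$ letters in $y$.

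Given a solution, list the lengths $|x_1|,\dots,|x_r|$, followed by all these numbers $a$, $b$, $a+b$. Call the list $(n_1,\dots,n_s)$. Its length is bounded in terms of the system. Its {\em type} consists of the following conditions:
\begin{itemize}
\item the value of each $n_i$ that is less than $3N$;
\item for every other $n_i$, the condition $n_i\ge3N$ and its residue modulo $N$;
\item all the relations $n_i=n_j$ and $n_i+n_j=n_k$ that hold.
\end{itemize}
If $(n_i')$ satisfies these conditions, then $n_i\mapsto n_i'$ extends to an admissible $f$. Applying $\sigma_f$ gives a solution with $|x_i|=n_i'$ for $i\le r$.

There are finitely many possible types, and we can list them. For each type consistent with the Presburger condition, compute one tuple $(n_i')$ satisfying both. Add the regular constraints $|x_i|=n_i'$ for $i\le r$, and apply Theorem \ref{we}. The required solution exists if and only if one of these tests succeeds.
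\end{proof}

\subsection{Acylindrical graphs of groups}

Consider a finite graph of groups with finitely generated vertex groups $G_v$. For an oriented edge $e$ starting at $v$, let $C_e\le G_v$ be the edge group, and let $\varphi_e:C_e\to C_{\bar e}$ be the gluing isomorphism. A {\em local formula} is an existential formula whose variables range over specified vertex groups. It is built from equations and inequations in these groups, and from the conditions $x\in C_e$, $x\notin C_e$ and $y=\varphi_e(x)$.

Let $G$ be the fundamental group and $T$ the Bass--Serre tree. The action on $T$ is {\em acylindrical} if, for some $k$, all segments of length $k$ have trivial pointwise stabilizer.

\begin{proposition}\label{combination}
If the action is acylindrical and satisfiability of local formulas is decidable, then the existential theory of $G$ is decidable.
\end{proposition}

\begin{proof}
We recall some facts from \cite[Section I.5]{Serre}. The path group is generated by the $G_v$ and the edges, subject to $e\bar e=1$ and $ce=e\varphi_e(c)$ for $c\in C_e$. Let $\Sigma$ be the disjoint union of the $G_v$ and the set of oriented edges, with inversion as its involution. A {\em path word} is a word $g_0e_1g_1\cdots e_ng_n$ over $\Sigma$, where $e_1\cdots e_n$ is an edge path and the $g_i$ lie in the groups of the vertices along it. It is {\em reduced} if it has no subword $eg\bar e$ with $g\in C_{\bar e}$.

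The elements of $G$ are represented by the reduced path words that are closed at the base vertex, and the length of such a word depends only on the element. A reduced path word with $n\ge1$ is nontrivial. So a path word is trivial exactly when successive replacements $eg\bar e\mapsto\varphi_{\bar e}(g)$ reduce it to $1$. For a given edge path, triviality is therefore a local formula in the letters $g_i$.

\medskip\noindent{\em Canonical representatives.}
An oriented edge of $T$ over $e$ is a coset $\gamma C_e$ in the path group, and its reverse is $\gamma eC_{\bar e}$. A {\em frame} of the edge is an element $\gamma$ of this coset. It determines the frame $\gamma e$ of the reverse edge.

The group $G$ acts freely on unoriented segments of length $2k+1$, because it acts without inversions. So we can choose a frame for the middle edge of each such segment, equivariantly and compatibly with reversal.

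Let $o$ be the base vertex of $T$, and let $g\in G$. Frame the edges of $[o,go]$ by this rule, except that the first $k$ and the last $k$ edges are framed arbitrarily. Suppose that the edges lie over $e_1,\dots,e_n$ and have frames $\gamma_1,\dots,\gamma_n$. Put
\[
g_0=\gamma_1,\qquad g_i=(\gamma_ie_i)^{-1}\gamma_{i+1}\quad(0<i<n),\qquad g_n=(\gamma_ne_n)^{-1}g .
\]
Then $w(g)=g_0e_1g_1\cdots e_ng_n$ is a reduced path word representing $g$. For $n=0$, let $w(g)$ be the letter $g$.

Suppose that $h_1h_2h_3=1$. The points $o$, $h_1o$ and $h_1h_2o$ span a tripod, whose $j$-th leg is shared by sides $j-1$ and $j$. Suppose that this leg has $m>2k$ edges. Then both sides give matching frames to its edges in positions $k+1,\dots,m-k$. Let $l_j$ be the subword of $w(h_j)$ from the first of these edge letters to the last. Then $\bar l_j$ is the corresponding subword of $w(h_{j-1})$. Let $a_j$ be the prefix of $w(h_j)$ before $l_j$, and let $b_{j-1}$ be the suffix of $w(h_{j-1})$ after $\bar l_j$. If $m\le2k$, let $l_j$, $a_j$ and $b_{j-1}$ be empty. We obtain
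\begin{equation}\label{tripod}
w(h_j)=a_j\,l_j\,c_j\,\bar l_{j+1}\,b_j\quad\text{in }\Sigma^*,\qquad |a_j|,|b_j|,|c_j|\le8k+1 .
\end{equation}
In the path group we have $b_{j-1}a_j=1$, since $a_j$ and $b_{j-1}$ join the same corner to the same frame in opposite directions. It follows that $c_1c_2c_3=1$. Conversely, if three words decompose as in \eqref{tripod} and these relations hold, then their product is trivial.

\medskip\noindent{\em Reduction to word equations.}
Give each edge letter its own colour. Let the colour of $g\in G_v$ record $v$, the edge groups containing $g$, whether $g=1$, and whether $g=g^{-1}$. There are finitely many colours, and each is defined by a local formula. Being a reduced closed path word is a regular condition on colours. So is being such a word and representing a nontrivial element.

Take a triangular system over $G$ with side conditions $x=g$ and $x\ne1$. Replace each variable by a variable for a reduced closed path word, and each equation by the word equations \eqref{tripod}. Spell out the words $a_j,b_j,c_j$, and the words for variables with a condition $x=g$, using variables $z_1,\dots,z_r$ for single letters. There are finitely many possibilities for the lengths, for the colours of the $z_i$, and for the set of equalities $z_i=z_j^{\pm1}$ that hold. We keep those for which the products $b_{j-1}a_j$ and $c_1c_2c_3$ run along closed edge paths.

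Each possibility gives word equations over $\Sigma$, regular conditions on colours, and a local formula $\psi(z_1,\dots,z_r)$. The formula expresses the relations in the path group, and fixes the colours and the pattern of equalities. The original system is solvable if and only if one of these problems is.

\medskip\noindent{\em Reduction to a finite alphabet.}
This step follows Diekert and Lohrey \cite{DL}. If $\psi$ is satisfiable, find one solution $(z_i')$ by search. Choose a finite set $\Sigma_0\subset\Sigma$, closed under the involution, that contains the $z_i'$ and a letter of every colour that occurs.

For any solution $(z_i)$ of $\psi$, the assignment $z_i\mapsto z_i'$ extends to a map $\Sigma\to\Sigma_0$ that preserves colours and the involution. Applied letter by letter, this map preserves the word equations and the regular conditions. So it suffices to solve the problem over $\Sigma_0$ with $z_i=z_i'$, and Theorem \ref{we} does this.
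\end{proof}

\subsection{Graph manifolds and the general case}

\begin{lemma}\label{local}
Suppose that the vertex groups are fundamental groups of compact orientable Seifert manifolds with nonempty incompressible boundary, and that the edge groups are those of boundary tori. Then satisfiability of local formulas is decidable.
\end{lemma}

\begin{proof}
Each vertex group is an extension $1\to\Z\to G_v\to\Gamma_v\to1$. Here $\Gamma_v$ is the group of the base orbifold, a free product of cyclic groups. Each $C_e\cong\Z^2$ is the preimage of an infinite cyclic subgroup $\langle c_e\rangle$.

Apply Lemma \ref{split} with $V=\Gamma_v$ and $\pi$ the identity. Every $x\in G_v$ is uniquely of the form $a_xs(\gamma_x)$, with $\gamma_x\in\Gamma_v$ and $a_x\in A(\gamma_x)\subset\frac1m\Z$. Split into finitely many cases according to the values $\theta(\gamma_x)$. The atomic conditions then translate as follows.
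\begin{itemize}
\item An equation becomes an equation in $\Gamma_v$ and a linear equation in the $a_x$.
\item The condition $x\ne1$ becomes ``$\gamma_x\ne1$ or $a_x\ne0$''.
\item Membership of $x$ in $C_e$ becomes membership of $\gamma_x$ in $\langle c_e\rangle$.
\item The condition $y=\varphi_e(x)$ says that $\gamma_x=c_e^{\,k}$ and $\gamma_y=c_{\bar e}^{\,k'}$, where $(a_y,k')$ is a fixed rational linear function of $(a_x,k)$.
\end{itemize}
For the last item, note that $a\,s(c_e)^k\mapsto(a,k)$ embeds $C_e$ in $\frac1m\Z\times\Z$ as a subgroup of finite index. Eliminating the $a_x$ leaves a Presburger condition on the exponents $k,k'$.

Represent elements of $\Gamma_v$ by their normal forms. The letters are the nontrivial elements of the finite factors, and the generators of the infinite factors with their inverses. Three normal forms have trivial product if and only if they can be written as $l_jd_j\bar l_{j+1}$, with $|d_j|\le1$ and $d_1d_2d_3=1$ in $\Gamma_v$. So equations in $\Gamma_v$ become word equations. The conditions on $\theta(\gamma_x)$, and the condition $\gamma_x\ne1$, are regular.

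Write $c_e=uwu^{-1}$, where all powers of the word $w$ are in normal form, and introduce a variable for $u^{-1}\gamma_xu$. Then $\gamma_x\in\langle c_e\rangle$ says that this variable lies in $w^*\cup\bar w^*$. In that case its length is $|k|\,|w|$. After splitting into cases according to the signs of the exponents, Lemma \ref{exponents} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifolds}]
Clearly (1) implies (2). The group of a prime summand is a retract of $\pi_1(M)$, and solvability of the Equation Problem passes to retracts. The problem is unsolvable for closed Nil manifolds \cite[Theorem A]{GL}. So (2) implies (3).

Assume (3). Decidability of the existential theory is preserved by free products \cite{DL}, so we may assume that $M$ is prime. If $M$ is geometric, then $\pi_1(M)$ is hyperbolic, virtually abelian, or virtually a central extension of a hyperbolic surface group. In each case Corollary \ref{uniform} applies.

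Otherwise, by geometrization, $M$ has a nontrivial JSJ decomposition into Seifert and hyperbolic pieces, and is not finitely covered by a torus bundle. The action on the JSJ tree is then acylindrical \cite[Lemma 2.4]{WZ}. Let $N$ be a maximal connected union of Seifert pieces. Its Bass--Serre tree embeds equivariantly in that of $M$, so the action of $\pi_1(N)$ is acylindrical too. By Proposition \ref{combination} and Lemma \ref{local}, the existential theory of $\pi_1(N)$ is decidable. This finishes the proof if $M$ is a graph manifold.

If $M$ has a hyperbolic piece, then $\pi_1(M)$ is torsion-free. It is hyperbolic relative to the groups $\pi_1(N)$ and the groups $\Z^2$ of the JSJ tori that have hyperbolic pieces on both sides \cite[Corollary E]{BW}. By \cite[Theorem 0.1]{Dah}, a torsion-free group that is hyperbolic relative to subgroups with decidable existential theories has decidable existential theory. This proves (1).
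\end{proof}

\end{document}
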